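\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\vol}{vol}

\title[Berezin-Li-Yau inequalities below exponent one]{Berezin-Li-Yau inequalities with a remainder term for Riesz exponents below one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Berezin's sharp bound on the Riesz means $\sum_k(\Lambda-\lambda_k)_+^\sigma$ of the Dirichlet Laplacian holds for $\sigma\geq 5/6$, on every open set and in every dimension. For $\sigma>5/6$ it holds with a correction of the order of the second Weyl term. For general sets these statements were known for $\sigma\geq1$ and for $\sigma\geq 3/2$, respectively. If $\sigma\geq1$ we determine the remainder up to constant factors. In particular, the Li-Yau bound on the sum of the first $N$ eigenvalues can be raised by $c_d\vol(\Omega)^{-2/d}N^{1+1/d}$, which answers a question of Weidl.
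\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^d$, $d\geq2$, be an open set and let $\lambda_1\leq\lambda_2\leq\dots$ be the min-max values of the Dirichlet Laplacian $-\Delta_\Om^D$. If $\Om$ has finite volume, these are its eigenvalues. We study the Riesz means
\[
S_{\sigma,d}(\Om,\La)=\sum_k(\La-\lambda_k)_+^\sigma\,,\qquad \La>0\,.
\]
For a bounded Lipschitz domain and $\sigma>0$ they satisfy, as $\La\to\infty$,
\begin{equation}\label{weyl}
S_{\sigma,d}(\Om,\La)=L^{cl}_{\sigma,d}\vol(\Om)\La^{\sigma+\frac d2}
-\frac14L^{cl}_{\sigma,d-1}|\partial\Om|\La^{\sigma+\frac{d-1}2}+o(\La^{\sigma+\frac{d-1}2})\,,
\end{equation}
see \cite{FL2}, where
\[
L^{cl}_{\sigma,d}=\int_{\R^d}(1-|p|^2)_+^\sigma\,\frac{dp}{(2\pi)^d}
=\frac{\Gamma(\sigma+1)}{(4\pi)^{d/2}\,\Gamma(\sigma+1+d/2)}\,.
\]

This formula raises two questions. The first is for which $\sigma$ the bound
\begin{equation}\label{berezin}
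S_{\sigma,d}(\Om,\La)\leq L^{cl}_{\sigma,d}\vol(\Om)\La^{\sigma+\frac d2}
\end{equation}
holds for all $\Om$ and $\La$. Its validity for one exponent implies its validity for all larger ones \cite{AL}. Berezin \cite{B} proved \eqref{berezin} for $\sigma\geq1$, and the case $\sigma=1$ is equivalent to the inequality of Li and Yau \cite{LY}
\begin{equation}\label{liyau}
\sum_{k=1}^N\lambda_k\geq s^{cl}_{1,d}(\Om,N):=\frac d{d+2}\bigl(L^{cl}_{0,d}\vol(\Om)\bigr)^{-\frac2d}N^{1+\frac2d}\,.
\end{equation}
The case $\sigma=0$ is P\'olya's conjecture. It is known, among other cases, for tiling domains \cite{P}, for balls \cite{FLPS} and, by a recent preprint of Tang and Wang \cite{TW}, for bounded simply connected planar domains. For convex sets Frank and Larson \cite{FL1} obtained \eqref{berezin} with some exponent below one which depends on $d$. For general sets, to our knowledge, no exponent below one has been reached in any dimension $d\geq 2$.

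The second question is whether \eqref{berezin} and \eqref{liyau} admit corrections of the order of the second term in \eqref{weyl}. For \eqref{liyau} this order is $N^{1+1/d}$. Melas \cite{M} found a correction of order $N$ involving the moment of inertia. Wang and Xie \cite{WX2} recently found one of order $N$ which, for bounded sets, involves only the volume. Frank, Larson and Pfeiffer \cite{FLP} treat all sets of finite volume, with a gain that is exponentially small at high energy. Under assumptions on the boundary of a planar domain, Kova\v r\'\i k, Vugalter and Weidl \cite{KVW} came arbitrarily close to the right order, and for convex sets this order is attained in \cite{FL1}.

For arbitrary open sets a correction of the right order was obtained by Weidl \cite{W} if $\sigma\geq3/2$; see \cite{GLW,La} for geometric versions. The restriction on $\sigma$ comes from the use of sharp Lieb-Thirring inequalities. Weidl asked whether his bound has an analogue for $\sigma=1$, and whether the term of Melas can be replaced by one of the order of the second Weyl term.

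We answer both of Weidl's questions in the affirmative, and we pass below $\sigma=1$. Without any assumption on the boundary we show that
\begin{itemize}
\item the bound \eqref{berezin} holds for all $\sigma\geq5/6$ in all dimensions,
\item for $\sigma>5/6$ it holds with Weidl's correction term and an explicit positive coefficient, and very thin parts of $\Om$ may be omitted from the volume,
\item for $\sigma\geq1$ the difference of the two sides of \eqref{berezin} is bounded above and below by one and the same geometric quantity,
\item the bound \eqref{liyau} holds with the additional term $c_d\vol(\Om)^{-2/d}N^{1+1/d}$.
\end{itemize}
We do not reach the range $0\leq\sigma<5/6$. Moreover, the part of $\Om$ which we may omit is smaller than the one in \cite{W}; see Remark \ref{remK}.

Section 2 contains the statements. In section 3 we prove the main inequality, and in section 4 the two-sided estimate and the improved Li-Yau bound.

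\section{Statement of the Results}

\subsection*{Notation}

We write $x=(x',t)\in\R^{d-1}\times\R$. For $x\in\Om$ let $l(x)$ be the length of the largest open interval in $t$-direction which contains $x$ and lies in $\Om$. This function is lower semicontinuous. Following \cite{W} we put
\[
\Om_\La=\{x\in\Om:\ l(x)>\pi\La^{-1/2}\}\,,\qquad
d_\La(\Om)=\int_{\Om_\La}\frac{dx}{l(x)}\,.
\]
The open sets $\Om_\La$ increase with $\La$. If $\vol(\Om_\La)<\infty$, then $d_\La(\Om)$ is the integral over $x'$ of the number of intervals longer than $\pi\La^{-1/2}$ in the section of $\Om$ over $x'$. With the positive constants
\[
\varepsilon_\mu=\inf_{A\geq1}\Bigl\{\frac A2B\Bigl(1+\mu,\frac12\Bigr)-\sum_{k\geq1}\Bigl(1-\frac{k^2}{A^2}\Bigr)_+^\mu\Bigr\}\,,
\]
Theorem 2.1 of \cite{W} states that for $\sigma\geq3/2$ and $\vol(\Om_\La)<\infty$
\begin{equation}\label{weidl}
S_{\sigma,d}(\Om,\La)\leq L^{cl}_{\sigma,d}\vol(\Om_\La)\La^{\sigma+\frac d2}
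-\varepsilon_{\sigma+\frac{d-1}2}L^{cl}_{\sigma,d-1}d_\La(\Om)\La^{\sigma+\frac{d-1}2}\,.
\end{equation}

For $\vol(\Om)<\infty$ we also use the quantity
\begin{equation}\label{Q}
Q_\La(\Om)=\min_{g\in H^1_0(\Om)}\int_\Om\bigl(\La^{-1}|\nabla g|^2+|1-g|^2\bigr)\,dx\,.
\end{equation}
It is the effective volume of a boundary layer of width $\La^{-1/2}$.

\subsection*{A basic estimate}

In any dimension let
\[
h(p)=|p|^2-1\,,\qquad m=(h_-+5h_+)^{1/6}\,,\qquad w=1/m\,,
\]
where $h_\pm=\max\{\pm h,0\}$. Using the one-dimensional $w$ we define, for $z>0$,
\[
\Phi(z)=\int_{-1}^1(1-p^2)\bigl(w(p)-w(p+2z)\bigr)\,dp\,.
\]
This function is negative for small $z$ and positive for large $z$. We compare it with
\[
T(z)=\frac32\int_0^1\omega(z/a)\,a^{5/6}\,da\,,\qquad\mbox{where}\quad
\omega(z)=\frac{z^2(z^2-1)}{(z^2+1)^2}\,.
\]

\begin{lemma}\label{basic}
For all $z>0$ we have $\Phi(z)\geq T(z)+10^{-3}\min\{z^2,1\}$.
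\end{lemma}

The elementary proof is given at the end of section 3.

\subsection*{Main Results}

\begin{theorem}\label{main}
For every $d\geq2$ there is a constant $K=K(d)\geq1$ with the following property. If $\Om\subset\R^d$ is open, $\La>0$, $\vol(\Om_{K\La})<\infty$ and $5/6\leq\sigma\leq3/2$, then
\begin{equation}\label{mainres}
S_{\sigma,d}(\Om,\La)\leq L^{cl}_{\sigma,d}\vol(\Om_{K\La})\La^{\sigma+\frac d2}
-\nu(\sigma,d)\frac{L^{cl}_{\sigma,d-1}}4\,d_\La(\Om)\La^{\sigma+\frac{d-1}2}\,.
\end{equation}
Here $\nu(5/6,d)=0$ and
\begin{equation}\label{nu}
\nu(\sigma,d)=4\varepsilon_{1+\frac d2}\,
\frac{\Gamma(\frac23)\,\Gamma(\sigma+\frac{d+1}2)}{\Gamma(\sigma-\frac56)\,\Gamma(2+\frac d2)}>0
\qquad\mbox{for}\quad\sigma>\frac56\,.
\end{equation}
In particular, \eqref{berezin} holds for all $\sigma\geq5/6$ and all open sets of finite volume.
\end{theorem}

\begin{theorem}\label{twosided}
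Let $\Om\subset\R^d$ be an open set of finite volume, let $\La>0$, and put
\[
R_\sigma(\La)=L^{cl}_{\sigma,d}\vol(\Om)\La^{\sigma+\frac d2}-S_{\sigma,d}(\Om,\La)\,.
\]
With positive constants which depend only on $\sigma$ and $d$ we have
\begin{align}
R_\sigma(\La)&\geq c_{\sigma,d}\,Q_\La(\Om)\La^{\sigma+\frac d2}&&\mbox{for}\quad\sigma>5/6\,,\label{lower}\\
R_\sigma(\La)&\leq C_{\sigma,d}\,Q_\La(\Om)\La^{\sigma+\frac d2}&&\mbox{for}\quad\sigma\geq1\,.\label{upper}
\end{align}
\end{theorem}

\begin{corollary}\label{cor}
For every open set $\Om\subset\R^d$ of finite volume, $\sigma>5/6$ and $\La>0$,
\begin{equation}\label{volonly}
S_{\sigma,d}(\Om,\La)\leq\Bigl(L^{cl}_{\sigma,d}-\frac{c_{\sigma,d}}{1+\vol(\Om)^{1/d}\La^{1/2}}\Bigr)\vol(\Om)\La^{\sigma+\frac d2}\,.
\end{equation}
Moreover, there is a constant $c_d>0$ such that
\begin{equation}\label{newliyau}
\sum_{k=1}^N\lambda_k\geq s^{cl}_{1,d}(\Om,N)+c_d\vol(\Om)^{-\frac2d}N^{1+\frac1d}\,,\qquad N\in\N\,.
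\end{equation}
\end{corollary}

\subsection*{Comments}

\begin{remark}
By \eqref{weyl} the order of the corrections in \eqref{mainres}, \eqref{volonly} and \eqref{newliyau} cannot be improved. For $\sigma\geq1$ Theorem \ref{twosided} says more: for no set and no energy can any remainder term exceed the one in \eqref{lower} by more than a fixed factor. As for explicit values, the evaluation $4\varepsilon_2>1.91$ from \cite{W} gives $\nu(1,2)>0.3$.
\end{remark}

\begin{remark}\label{remK}
Like \eqref{weidl}, the bound \eqref{mainres} covers many sets of infinite volume. However, our $K$ is larger than one, and we do not know whether $K=1$ is admissible for $\sigma=1$. Note that
\[
\vol(\Om_{K\La}\setminus\Om_\La)\leq\pi\La^{-1/2}\bigl(d_{K\La}(\Om)-d_\La(\Om)\bigr)\,.
\]
Hence the loss is of lower order than the correction whenever $d_\La(\Om)$ stays bounded as $\La\to\infty$.
\end{remark}

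\begin{remark}
We do not expect the exponent $5/6$ to be optimal. It is chosen so that Lemma \ref{basic} can be checked by hand. In contrast to \eqref{weidl}, Theorem \ref{main} has no magnetic counterpart for $\sigma<1$, since then \eqref{berezin} fails already for a constant field in the plane \cite{FLW}.
\end{remark}

\section{The proof of the main result}

In Steps 1--4 we show that for a suitable $K=K(d)$
\begin{equation}\label{goal}
S_{5/6,d}(\Om,1)\leq L^{cl}_{5/6,d}\vol(\Om_K)\,.
\end{equation}
As in \cite{B,LY} we apply Bessel's inequality to plane waves, but we do so in a scalar product whose weight $m$ vanishes on the sphere $|p|=1$. (The weight $|p|^2$ is used in \cite{WX1} to bound individual eigenvalues.) The weight causes an error, which turns out to have the favourable sign. Step 5 produces the correction term.

Let $\chi$ be the characteristic function of $\Om_K$, a set which we assume to have finite volume. Functions of $p$ act as Fourier multipliers on $L^2(\R^d)$. Under the unitary Fourier transform, multiplication by $\chi$ has an integral kernel $\chi(p,q)$ with
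\begin{equation}\label{rho}
|\chi(p,q)|^2=\rho(p-q)\,,\qquad
\rho(\xi)=(2\pi)^{-2d}\Bigl|\int\chi(x)e^{-i\xi\cdot x}dx\Bigr|^2\,.
\end{equation}
The function $\rho$ is even and $\int\rho\,d\xi=(2\pi)^{-d}\int\chi\,dx$. We put
\begin{equation}\label{Pdef}
P=\int_{\R^d}\min\{|\xi|^2,1\}\,\rho(\xi)\,d\xi\,.
\end{equation}

\subsection*{Step 1: A variational argument}

Let $\zeta(p)=|p|^2/5$ for $|p|\geq2$ and $\zeta(p)=0$ otherwise. Then
\begin{equation}\label{young}
s^{5/6}m+\zeta\leq\tfrac56(h+s)+h_-\,,\qquad 0<s\leq1\,.
\end{equation}
Indeed, the right side equals $\frac56s+\frac16(h_-+5h_+)$, so for $|p|<2$ this is the inequality between the geometric and the arithmetic mean. For $|p|\geq2$ we have $h\geq3$, hence $m\leq0.53\,h$ and $\zeta\leq\frac4{15}h$, and $0.53+\frac4{15}<\frac56$.

Let $\mathcal V\subset C_0^\infty(\Om)$ be a subspace of finite dimension $N$ on which the form $\langle u,hu\rangle=\|\nabla u\|^2-\|u\|^2$ is negative definite. Let $-1\leq-s_1\leq\dots\leq-s_N<0$ be the eigenvalues of this form on $\mathcal V$. Since $C_0^\infty(\Om)$ is a form core, $S_{5/6,d}(\Om,1)$ is the supremum of $\sum_js_j^{5/6}$ over all such $\mathcal V$.

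On the span of the first $j$ eigenvectors we have $\langle u,(h+s_j)u\rangle\leq0$, and so by \eqref{young}
\[
\langle u,(h_--\zeta)u\rangle\geq s_j^{5/6}\langle u,mu\rangle\,.
\]
Equip $\mathcal V$ with the scalar product $\langle u,mv\rangle$. By the min-max principle the $j$th largest eigenvalue of the form of $h_--\zeta$ with respect to this scalar product is at least $s_j^{5/6}$. Taking the trace in a basis $v_1,\dots,v_N$ of $\mathcal V$ with $\langle v_i,mv_j\rangle=\delta_{ij}$, we find
\begin{equation}\label{step1}
\sum_js_j^{5/6}\leq\sum_j\langle v_j,(h_--\zeta)v_j\rangle\,.
\end{equation}

\subsection*{Step 2: Removing the short intervals}

Let $0<\delta\leq1/5$ and $K=19+\delta^{-1}+\delta^{-2}$. Fix a Lipschitz function $0\leq\eta\leq1$ with $\eta(p)=1$ for $|p|\leq2$ and $\eta(p)=0$ for $|p|\geq3$. Put $\varphi(p)=p_d^2\,\eta(p)$, so that $0\leq\varphi\leq9$. We claim that every $v\in C_0^\infty(\Om)$ satisfies
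\begin{equation}\label{step2}
\langle v,(h_--\zeta)v\rangle\leq\|h_-^{1/2}\chi v\|^2+\delta\|[h_-,\chi]v\|^2+\delta\|[\varphi,\chi]v\|^2\,.
\end{equation}

Let $r=(1-\chi)v$. For fixed $x'$ the support of $v(x',\cdot)$ meets only finitely many of the intervals which make up the section of $\Om$, and $\chi$ is constant on each of them. Thus $r(x',\cdot)$ is smooth and compactly supported in a union of disjoint open intervals of length at most $\pi K^{-1/2}$. Therefore $\partial_tr=(1-\chi)\partial_tv$ and $K\|r\|^2\leq\|\partial_tr\|^2$. Using $\chi r=0$ we obtain
\begin{align*}
\|\partial_tr\|^2=\langle\partial_tr,\partial_tv\rangle
&=\langle r,\varphi r\rangle+\langle r,[\varphi,\chi]v\rangle+\langle\partial_tr,(1-\eta)\partial_tv\rangle\\
&\leq\tfrac{19}2\|r\|^2+\tfrac12\|[\varphi,\chi]v\|^2+\tfrac12\|\partial_tr\|^2+\tfrac52\langle v,\zeta v\rangle\,.
\end{align*}
It follows that
\[
(1+\delta^{-1})\|r\|^2=\delta(K-19)\|r\|^2\leq\delta\|[\varphi,\chi]v\|^2+\langle v,\zeta v\rangle\,.
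\]
On the other hand, since $h_-\leq1$,
\begin{align*}
\langle v,h_-v\rangle&=\|h_-^{1/2}\chi v\|^2+2\operatorname{Re}\langle r,[h_-,\chi]v\rangle+\langle r,h_-r\rangle\\
&\leq\|h_-^{1/2}\chi v\|^2+\delta\|[h_-,\chi]v\|^2+(1+\delta^{-1})\|r\|^2\,.
\end{align*}
The last two estimates give \eqref{step2}.

\subsection*{Step 3: Bessel's inequality}

The functions $m^{1/2}\hat v_j$ are orthonormal in $L^2(\R^d)$. If an operator $X$ has the kernel $X(p,q)$ in Fourier space, Bessel's inequality for each fixed $p$ yields
\[
\sum_j\|Xv_j\|^2\leq\iint|X(p,q)|^2\,w(q)\,dq\,dp\,.
\]
We take $X=h_-^{1/2}\chi$ and use $h_-w=h_-^{5/6}$. This gives
\[
\sum_j\|h_-^{1/2}\chi v_j\|^2\leq\iint h_-(p)w(p+\xi)\rho(\xi)\,dp\,d\xi
=L^{cl}_{5/6,d}\vol(\Om_K)-\int\Phi_d\,\rho\,d\xi\,,
\]
where
\[
\Phi_d(\xi)=\int_{\R^d}h_-(p)\bigl(w(p)-w(p+\xi)\bigr)\,dp\,.
\]
Next let $f$ be $h_-$ or $\varphi$. The commutator $[f,\chi]$ has the kernel $(f(p)-f(q))\chi(p,q)$. The function $f$ is Lipschitz and supported in a ball of radius $3$, and the integrals of $w$ over all balls of this radius are uniformly bounded. Hence $\int|f(q+\xi)-f(q)|^2w(q)\,dq$ is bounded by a constant times $\min\{|\xi|^2,1\}$. Together with \eqref{step1} and \eqref{step2} we arrive at
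\begin{equation}\label{step3}
S_{5/6,d}(\Om,1)\leq L^{cl}_{5/6,d}\vol(\Om_K)-\int\Phi_d\,\rho\,d\xi+\delta\,C_dP\,,
\end{equation}
where $C_d$ depends only on $d$.

\subsection*{Step 4: The sign of the error}

The function $\Phi_d$ is not positive, so we have to use that $\rho$ comes from a characteristic function. We claim that
\begin{equation}\label{omega}
\int_{\R^d}\omega(|\xi|/a)\,\rho(\xi)\,d\xi\geq0\qquad\mbox{for all}\quad a>0\,.
\end{equation}
As $\chi$ takes only the values $0$ and $1$, Plancherel's theorem gives
\[
2(2\pi)^d\int(1-\cos\xi\cdot y)\rho(\xi)\,d\xi=\|\chi(\cdot+y)-\chi\|_{L^2}^2=\|\chi(\cdot+y)-\chi\|_{L^1}\,.
\]
The right side is subadditive in $y$, a familiar property of the covariogram of a set. Put $y=\alpha Z$ and average over a centred Gaussian vector $Z$ with covariance $2a^{-2}I$. We see that the bounded function
\[
\psi(\alpha)=\int\bigl(1-e^{-\alpha^2|\xi|^2/a^2}\bigr)\rho(\xi)\,d\xi
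\]
satisfies $\psi(\alpha)+\psi(\beta)-\psi(\alpha+\beta)\geq0$. We integrate this inequality over $\alpha,\beta>0$ against the symmetric weight
\[
W(\alpha,\beta)=\alpha\beta(\alpha+\beta)\,e^{-\frac43(\alpha^2+\alpha\beta+\beta^2)}\,.
\]
Since $W(\alpha,-\alpha-\beta)=W(\alpha,\beta)$ and $W(\alpha,-\beta)=-W(\beta,\alpha-\beta)$, the resulting coefficient of $\psi(\alpha)$ is
\begin{align*}
2\int_0^\infty W(\alpha,\beta)\,d\beta-\int_0^\alpha W(\beta,\alpha-\beta)\,d\beta
&=\int_\R W(\alpha,\beta)\,d\beta\\
&=\alpha e^{-\alpha^2}\int_\R\Bigl(u^2-\frac{\alpha^2}4\Bigr)e^{-\frac43u^2}du\,.
\end{align*}
This is a positive multiple of $(3\alpha-2\alpha^3)e^{-\alpha^2}$. Now \eqref{omega} follows from
\[
\int_0^\infty(3\alpha-2\alpha^3)e^{-\alpha^2}\bigl(1-e^{-\alpha^2z^2}\bigr)\,d\alpha=\tfrac12\,\omega(z)\,.
\]

By \eqref{omega} we have $\int T(|\xi|/a)\rho(\xi)\,d\xi\geq0$ for all $a>0$. In the integral defining $\Phi_d(\xi)$ let $p'$ be the component of $p$ orthogonal to $\xi$, and rescale the parallel component by $\kappa=(1-|p'|^2)^{1/2}$. Then
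\[
\Phi_d(\xi)=\int_{|p'|<1}\kappa^{8/3}\,\Phi\Bigl(\frac{|\xi|}{2\kappa}\Bigr)\,dp'\,,
\]
and Lemma \ref{basic} implies
\[
\int\Phi_d\,\rho\,d\xi\geq c_d'P\,,\qquad c_d'=\frac1{4000}\int_{|p'|<1}\kappa^{8/3}\,dp'\,.
\]
With the choice $\delta=\min\{1/5,c_d'/C_d\}$ the bound \eqref{step3} gives \eqref{goal}.

\subsection*{Step 5: The correction term}

Fix $\La>0$ and a finite number $V\geq\vol(\Om_{K\La})$. Put
\[
R_\sigma(E)=L^{cl}_{\sigma,d}\,VE^{\sigma+\frac d2}-S_{\sigma,d}(\Om,E)\,,\qquad0<E\leq\La\,.
\]
Since $\Om_{KE}\subset\Om_{K\La}$, scaling \eqref{goal} shows that $R_{5/6}(E)\geq0$ for these $E$. For $\sigma>\tau\geq 5/6$ the identity of Aizenman and Lieb \cite{AL}, which is Euler's Beta integral applied to each term, reads
\begin{equation}\label{AL}
R_\sigma(\La)=\frac{\Gamma(\sigma+1)}{\Gamma(\tau+1)\Gamma(\sigma-\tau)}\int_0^\La(\La-E)^{\sigma-\tau-1}R_\tau(E)\,dE\,.
\end{equation}
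With $\tau=5/6$ it shows that $R_\sigma(\La)\geq0$ for all $\sigma\geq5/6$. It also allows us to move a remainder to \emph{smaller} exponents; compare the extrapolation arguments for convex sets in \cite{FL1}. Indeed, $(1-E/\La)^{\sigma-11/6}$ decreases with $\sigma$, and therefore
\begin{equation}\label{mono}
\sigma\mapsto\frac{\Gamma(\sigma-\frac56)}{\Gamma(\sigma+1)}\,\La^{-\sigma}R_\sigma(\La)
\quad\mbox{is non-increasing for}\quad\sigma>\frac56\,.
\end{equation}
Now take $V=\vol(\Om_{K\La})\geq\vol(\Om_\La)$. By \eqref{weidl} we have
\[
R_{3/2}(\La)\geq\varepsilon_{1+\frac d2}L^{cl}_{3/2,d-1}\,d_\La(\Om)\La^{1+\frac d2}\,.
\]
Hence, for $5/6<\sigma\leq3/2$,
\[
R_\sigma(\La)\geq\frac{\Gamma(\sigma+1)\Gamma(\frac23)}{\Gamma(\sigma-\frac56)\Gamma(\frac52)}\,
\varepsilon_{1+\frac d2}L^{cl}_{3/2,d-1}\,d_\La(\Om)\La^{\sigma+\frac{d-1}2}\,.
\]
This is \eqref{mainres} with the constant \eqref{nu}. To complete the proof of Theorem \ref{main} it remains to verify Lemma \ref{basic}.

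\subsection*{Proof of the basic estimate}

Write $\Phi(z)=F(0)-F(2z)$ with $F(y)=\int_{-1}^1(1-p^2)w(p+y)\,dp$. We need the values
\[
b=5^{-1/6}=0.76472\ldots,\qquad
I=\int_{-1}^1w\,dp=B\bigl(\tfrac12,\tfrac56\bigr)=2.24050\ldots,
\]
and $F(0)=\frac58I=1.40031\ldots$. Since $\omega(z/a)=\partial_a\bigl(az^2/(z^2+a^2)\bigr)$, an integration by parts gives
\begin{equation}\label{T}
T(z)=\frac32\,\frac{z^2}{1+z^2}-\frac54\int_0^1\frac{z^2a^{5/6}}{z^2+a^2}\,da\,.
\end{equation}

\emph{The case $z\geq1$.} The mean of $a^2$ under the probability measure $\frac{11}6a^{5/6}da$ on $(0,1)$ is $\frac{11}{23}<\frac12$. By Jensen's inequality
\[
T(z)\leq\frac32\,\frac{z^2}{1+z^2}-\frac{15}{22}\,\frac{z^2}{z^2+\frac12}\,.
\]
For $z\geq1$ both the right side and $\Phi$ are increasing. Bounding the convex function $(1+s)^{-1/6}$ by its chord, we get
\begin{align*}
F(2)&=2^{8/3}b\int_0^1s^{5/6}(1-s)(1+s)^{-1/6}ds\\
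&\leq2^{8/3}b\,\tfrac{36}{187}\Bigl(1-\tfrac{11}{23}\bigl(1-2^{-1/6}\bigr)\Bigr)<0.8861\,,
\end{align*}
so that $\Phi(1)>0.514$. As $w$ is convex on $(1,\infty)$, we have $F(y)\leq\frac23(w(y-1)+w(y+1))$ for $y>2$. This yields $F(3)<0.75$, $F(4)<0.67$ and $F(6)<0.57$. We evaluate $\Phi$ at the left end and the bound on $T$ at the right end of each of the following intervals:
\[
\begin{array}{c|cccc}
z\in&[1,3/2]&[3/2,2]&[2,3]&[3,\infty)\\ \hline
\Phi(z)\geq&0.51&0.65&0.73&0.83\\
T(z)\leq&0.49&0.60&0.71&0.82
\end{array}
\]
This proves the lemma for $z\geq1$.

\emph{The case $0<z<1$.} The second derivative of $(1-p^2)_+$ is $2\delta_1+2\delta_{-1}-2\cdot\mathbf 1_{(-1,1)}$. Hence the even function $F$ is continuously differentiable, and
\[
F''(y)=2w(y-1)+2w(y+1)-2\int_{y-1}^{y+1}w\,dp\,.
\]
Put
\[
w_-(z)=w(2z-1)=\bigl(4z(1-z)\bigr)^{-1/6},\qquad w_+(z)=w(2z+1)=b\bigl(4z(1+z)\bigr)^{-1/6}.
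\]
Then $\Phi(0)=\Phi'(0)=0$ and
\[
\Phi''(z)=8I-8\bigl(w_-(z)+w_+(z)\bigr)-16\int_0^z(w_--w_+)\,ds\,.
\]
Since $b<1$, all coefficients in the expansions
\[
w_-\pm w_+=2^{-1/3}z^{-1/6}\Bigl((1\pm b)+\frac{1\mp b}6\,z+\dots\Bigr)
\]
are positive. Integrating twice we obtain
\[
\Phi(z)=4Iz^2-z^{11/6}\sum_{n\geq0}a_nz^n\,,\qquad a_n>0\,,
\]
with
\[
a_0=\tfrac{36}{55}\,2^{8/3}(1+b)=7.3343\ldots,\qquad
a_1=\tfrac{42}{85}\,2^{8/3}(1-b)=0.7381\ldots.
\]
Letting $z\to1$ we find $\sum_{n\geq2}a_n=4I-a_0-a_1-\Phi(1)<0.38$. Thus
\begin{equation}\label{Philow}
z^{-11/6}\,\Phi(z)\geq4Iz^{1/6}-a_0-0.74\,z-0.38\,z^2\,.
\end{equation}
To estimate \eqref{T} we use
\[
\int_0^\infty\frac{a^{5/6}\,da}{z^2+a^2}=\frac{\pi z^{-1/6}}{2\sin\frac\pi{12}}\,,\qquad
\frac{a^{5/6}}{z^2+a^2}\leq a^{-7/6}-\frac{z^2}{1+z^2}\,a^{-19/6}\quad(a\geq1)\,.
\]
This gives
\begin{equation}\label{Tup}
z^{-11/6}\,T(z)\leq9z^{1/6}-\frac{5\pi}{8\sin\frac\pi{12}}-\frac{27}{13}\,\frac{z^{13/6}}{1+z^2}\,.
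\end{equation}
Here $5\pi/(8\sin\frac\pi{12})=7.5863\ldots$ and $0<9-4I<0.038$. Subtracting \eqref{Tup} from \eqref{Philow} we get
\[
z^{-11/6}\bigl(\Phi(z)-T(z)\bigr)\geq0.21-0.74\,z-0.38\,z^2+\frac{27}{13}\,\frac{z^{13/6}}{1+z^2}\,.
\]
For $z\leq1/5$ the right side exceeds $0.04$. On $[1/5,1]$ the concave function $2z^{1/6}-1-z^2$ is non-negative, since it is so at both ends. There the right side is at least
\[
0.21-0.74\,z+0.658\,z^2\geq0.21-\frac{0.74^2}{4\cdot0.658}>10^{-3}\,.
\]
As $z^{11/6}\geq z^2$, the lemma is proved. \qed

\section{The size of the remainder}

We now prove Theorem \ref{twosided} and Corollary \ref{cor}. In this section $\chi$ is the characteristic function of $\Om$ itself, and $\rho$ and $P$ are defined by \eqref{rho} and \eqref{Pdef}. We put $e_p(x)=(2\pi)^{-d/2}e^{ip\cdot x}\chi(x)$ and let $u_k$ be orthonormal eigenfunctions. The letters $c$ and $C$ denote positive constants which depend only on $d$. We begin with $\sigma=1$, where by scaling we may assume that $\La=1$.

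\subsection*{The lower bound}

We write the remainder as a sum of squares, in the spirit of \cite{FLLS}. The leakage of Fourier mass across the sphere $|p|=1$, which this sum measures, is also the source of the gains in \cite{FLP,WX2}.

Let $\gamma$ be the projection onto the span of the $u_k$ with $\lambda_k<1$, and let $\gamma'=\chi-\gamma$. Denote by $\gamma(q,p)$ and $\gamma'(q,p)$ the Fourier transforms of $\gamma e_p$ and $\gamma'e_p$ at $q$. Then $|\gamma(q,p)|=|\gamma(p,q)|$ and
\[
\int|\gamma(q,p)|^2dq=\sum_{\lambda_k<1}|\hat u_k(p)|^2=\frac{\vol(\Om)}{(2\pi)^d}-\int|\gamma'(q,p)|^2dq\,.
\]
Since $1-\lambda_k=\int(h_--h_+)|\hat u_k|^2dp$, it follows that
\begin{equation}\label{squares}
R_1(1)=\iint\Bigl(h_-(p)|\gamma'(q,p)|^2+h_+(q)|\gamma(q,p)|^2\Bigr)\,dq\,dp\,.
\end{equation}
From $|\gamma(q,p)+\gamma'(q,p)|^2=\rho(q-p)$ we deduce
\begin{equation}\label{RP}
R_1(1)\geq\frac12\iint\min\{h_-(p),h_+(p+\xi)\}\,\rho(\xi)\,dp\,d\xi\geq cP\,.
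\end{equation}
For the last inequality put $\epsilon=\min\{|\xi|,1\}$ and consider those $p$ for which $p\cdot\xi\geq\frac12|p||\xi|$ and $1-\frac\epsilon4\leq|p|\leq1-\frac\epsilon8$. They form a set of volume at least $c\epsilon$. On this set $|p+\xi|\geq1+\frac\epsilon4$, so the minimum is at least $\epsilon/8$.

Next we insert the function $(2\pi)^{d/2}e^{-ip\cdot x}\gamma e_p\in H_0^1(\Om)$ into \eqref{Q}. This gives
\[
Q_1(\Om)\leq(2\pi)^d\int\Bigl(|q-p|^2|\gamma(q,p)|^2+|\gamma'(q,p)|^2\Bigr)\,dq\,.
\]
We integrate over $|p|\leq1/2$, where $h_-(p)\geq3/4$. If $|q|\geq2$, then $|q-p|^2\leq3h_+(q)$. If $|q|<2$, then $|q-p|\leq5/2$, and we use $|\gamma(q,p)|^2\leq2\rho(q-p)+2|\gamma'(q,p)|^2$. By \eqref{squares} and \eqref{RP} we conclude that
\[
Q_1(\Om)\leq C\bigl(R_1(1)+P\bigr)\leq CR_1(1)\,.
\]

\subsection*{The upper bound}

The minimiser in \eqref{Q} is $g=(-\Delta_\Om^D+1)^{-1}1$. It satisfies $0\leq g\leq1$ and $\|\nabla g\|^2=\int_\Om g(1-g)\,dx$, whence $Q_1(\Om)=\int_\Om(1-g)\,dx$. We use trial functions of the type employed by Kr\"oger \cite{Kr}. Expanding $ge_p$ in eigenfunctions gives
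\[
(2\pi)^{-d}\bigl((1-|p|^2)\|g\|^2-\|\nabla g\|^2\bigr)=\|ge_p\|^2-\|\nabla(ge_p)\|^2
\leq\sum_k(1-\lambda_k)_+|\widehat{gu_k}(p)|^2\,.
\]
We integrate over $|p|<1$ and use $\|gu_k\|\leq1$. The result is
\[
R_1(1)\leq L^{cl}_{1,d}\int_\Om(1-g^2)\,dx+L^{cl}_{0,d}\|\nabla g\|^2
\leq\bigl(2L^{cl}_{1,d}+L^{cl}_{0,d}\bigr)Q_1(\Om)\,.
\]

\subsection*{Other exponents}

For $5/6<\sigma<1$ the bound \eqref{lower} follows from the case $\sigma=1$ and from \eqref{mono} with $V=\vol(\Om)$. For $\sigma>1$ both \eqref{lower} and \eqref{upper} follow from \eqref{AL} with $\tau=1$, because by \eqref{Q}
\[
Q_\La(\Om)\leq Q_E(\Om)\leq\frac\La E\,Q_\La(\Om)\,,\qquad0<E\leq\La\,.
\]
This proves Theorem \ref{twosided}. \qed

\subsection*{Bounds in terms of the volume}

With $g$ as above, the function $f=2g-g^2$ belongs to $W^{1,1}(\R^d)$ and vanishes outside $\Om$. We have $\|\nabla f\|_{L^1}=2\int_\Om(1-g)|\nabla g|\,dx\leq Q_1(\Om)$. The inequalities of H\"older and Sobolev give
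\[
\vol(\Om)-Q_1(\Om)\leq\|f\|_{L^1}\leq\vol(\Om)^{1/d}\|f\|_{L^{d/(d-1)}}\leq\vol(\Om)^{1/d}Q_1(\Om)\,.
\]
After scaling this reads
\[
Q_\La(\Om)\geq\frac{\vol(\Om)}{1+\vol(\Om)^{1/d}\La^{1/2}}\,,
\]
and \eqref{volonly} follows from \eqref{lower}. Finally, choose $\La$ such that $L^{cl}_{0,d}\vol(\Om)\La^{d/2}=N$. Then
\[
\sum_{k=1}^N\lambda_k\geq N\La-S_{1,d}(\Om,\La)=s^{cl}_{1,d}(\Om,N)+R_1(\La)\,.
\]
By \eqref{volonly} we have $R_1(\La)\geq c\La N^{1-1/d}$, which is \eqref{newliyau}. \qed

\end{document}
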